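\documentclass[a4paper,12pt]{article}
\usepackage[a4paper,centering,scale=.76]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\X}{\mathbb X}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\bp}{\mathbf p}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\rad}{rad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The directed spanning forest for an arbitrary norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take a homogeneous Poisson process in $\R^d$, or the open sites of Bernoulli percolation on $\Z^d$, and join each point to the nearest point having a larger last co-ordinate, distance being measured in an arbitrary norm. We prove that, almost surely, this graph is one tree for $d=2,3$, consists of infinitely many trees for $d\geq4$, and has no bi-infinite path in any dimension. For Poisson points and $d\geq3$ the dichotomy was known only for the $L_1$, $L_2$ and $L_\infty$ norms. We also find, in every dimension, the order of the coalescence probabilities and of the density of surviving paths. For $d=2$ and every norm, the scaled paths converge to the Brownian web.
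\end{abstract}

\section{Introduction}

Let $d\geq2$ and let $\|\cdot\|$ be a norm on $\R^d$. For $x\in\R^d$ we call the last co-ordinate $x(d)$ the \emph{height} of $x$, and we write $\bar x\in\R^{d-1}$ for the remaining co-ordinates. We consider two random vertex sets $V$. In the \emph{Poisson model}, $V$ is a homogeneous Poisson process on $\X=\R^d$. In the \emph{lattice model}, the sites of $\X=\Z^d$ belong to $V$ independently with probability $p\in(0,1)$. Vertices carry i.i.d.\ uniform labels. For $x\in\R^d$, let $h(x)$ minimise $\|y-x\|$ among the $y\in V$ with $y(d)>x(d)$, a tie being won by the smallest label. The \emph{directed spanning forest} (DSF) is the graph $G$ on $V$ with edges $\langle x,h(x)\rangle$, $x\in V$. The \emph{path} from $x$ is the sequence $x,h(x),h^2(x),\dots$, and $x\in V$ is a \emph{descendant} of each later vertex on its path.

The Poisson model was introduced by Baccelli and Bordenave \cite{BB07}. For the Euclidean plane, Coupier and Tran \cite{CT13} showed that $G$ is a tree without bi-infinite paths, and Coupier {\it et al.}\ \cite{CSST21} proved convergence to the Brownian web. Pal and Saha \cite{PS25} treated the planar $L_\infty$ model. Roy, Saha and Sarkar \cite{RSS16} studied the lattice model with the $L_1$ norm. They proved that $G$ is connected if and only if $d\le3$, obtained the Brownian web for $d=2$, and remarked that the same should hold for the $L_2$ norm. This dichotomy had been found earlier in models with more independence (Ferrari {\it et al.}\ \cite{FLT04}, Gangopadhyay {\it et al.}\ \cite{GRS04}).

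The closest earlier work is that of Garcia-Sanchez \cite{GS25} on the Poisson model. He proved the dichotomy in all dimensions for the $L_1$, $L_2$ and $L_\infty$ norms, and convergence to the Brownian web for all planar $L_q$ norms. His argument for $d\geq3$ rests on a stochastic domination whose geometric input fails in general, and the other values of $q$ were left open. It has also been conjectured that the Euclidean DSF has no bi-infinite path in any dimension (see Flammant \cite{Fl24}). In the plane this property is equivalent to connectedness \cite{GS26}; we know of no earlier proof of it for $d\geq3$. Our first theorem settles both questions for every norm.

\begin{theorem}\label{thm:main}
In either model and for every norm, the following hold almost surely.
\begin{itemize}
\item[(a)] $G$ is a single tree for $d=2,3$, and has infinitely many components for $d\geq4$.
\item[(b)] Every vertex has finitely many descendants. In particular each component has one end, and there is no bi-infinite path.
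\end{itemize}
\end{theorem}

Our second result is a quantitative form of both parts. Let $g_t(x)$ be the first point of the path from $x$ with height greater than $t$, and put
\[
\cT(x,y):=\inf\{t: g_t(x)=g_t(y)\},\qquad S_t:=\{g_t(x):x\in V,\ x(d)\le0\}\quad(t\geq0).
\]
Thus $\cT(x,y)<\infty$ exactly when the two paths merge, and $S_t$ has one point for each path that comes from below level $0$ and is distinct from the others at level $t$. Let $\theta(t):=\E\,\#\{y\in S_t:\bar y\in[0,1)^{d-1}\}$. We write $|\cdot|$ for the supremum norm, and $\asymp$ for equality up to constant factors depending only on the model.

\begin{theorem}\label{thm:rates}
Take either model and any norm. Let $x,y\in\X$ have height $0$, and let $r=|x-y|$.
\begin{itemize}
\item[(a)] For all sufficiently large $r$ and all $t\geq r^2$,
\[
\P(\cT(x,y)>t)\asymp \frac r{\sqrt t}\quad(d=2),\qquad
\P(\cT(x,y)>t)\asymp \frac{\log r}{\log t}\quad(d=3).
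\]
\item[(b)] For $d\geq4$ there is a Euclidean norm $|\cdot|_*$ on $\R^{d-1}$ such that
\[
\P(\cT(x,y)<\infty)=(1+o(1))\,|\bar x-\bar y|_*^{3-d}\quad\text{as }r\to\infty.
\]
\item[(c)] For $t\geq2$,
\[
\theta(t)\asymp t^{-1/2}\quad(d=2),\qquad \theta(t)\asymp \frac{\log t}{t}\quad(d=3),\qquad \theta(t)\asymp \frac1t\quad(d\geq4).
\]
\end{itemize}
\end{theorem}

The orders in (c) are those of coalescing random walks on $\Z^{d-1}$ (Bramson and Griffeath \cite{BG80}). Upper bounds of order $t^{-1/2}$ for particular planar norms appear in \cite{RSS16,CSST21,PS25}. We do not identify the leading constants in (a) and (c).

For the scaling limit we use the framework of Fontes {\it et al.}\ \cite{FINR04}. Let $\Pi$ be their space of continuous paths $\pi$ with values in $[-\infty,\infty]$ and starting times $s_\pi\in[-\infty,\infty]$. Convergence in $\Pi$ amounts to convergence of the starting times together with locally uniform convergence. Let $\mathcal H$ be the space of compact subsets of $\Pi$ with the Hausdorff metric. The Brownian web $\mathcal W\in\mathcal H$ is the closure of a family of coalescing standard Brownian motions started from the points of $\Q^2$. For $d=2$, joining $x,h(x),h^2(x),\dots$ by line segments gives the graph of a function $\pi^x$ of the height. Given $\beta\in\R$ and $\sigma>0$, set
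\[
\pi^x_n(t):=\frac{\pi^x(n^2t)-\beta n^2t}{\sigma n},
\]
and let $\mathcal X_n$ be the closure of $\{\pi_n^x:x\in V\}$ in $\Pi$. The drift $\beta$ is needed because the norm may have no reflection symmetry.

\begin{theorem}\label{thm:web}
Let $d=2$. In either model and for every norm, there are $\beta\in\R$ and $\sigma>0$ such that $\mathcal X_n$ converges in distribution to $\mathcal W$ in $\mathcal H$.
\end{theorem}

\begin{remark}
Theorems \ref{thm:main} and \ref{thm:rates} use only that $\|\cdot\|$ is a Borel function comparable to $|\cdot|$. They therefore hold also for the $L_q$ quasi-norms with $0<q<1$ and for non-symmetric gauges. Convexity is used only in Section \ref{sec:web}.
\end{remark}

As in \cite{RSS16}, we record the explored region as a history, cut the paths at regeneration times, and compare distant paths with independent ones. The earlier proofs control the history one step at a time, using the shape of the unit ball to locate unexplored space near the current vertex. For a general norm we have no such information, and we replace it by two observations. First, a path cannot take many short steps while gaining little height, because a Poisson process contains few long increasing chains. This controls the history after a block of steps, whatever its shape. Second, a bounded history need not be escaped. With probability bounded below it is swallowed by a larger empty box of a fixed shape, and this gives an exact regeneration. Renewal through a local pattern was used in \cite{CSST21,GS25}; ours is in the spirit of Nummelin's splitting \cite{Nu78}. The resulting Markov chain is analysed with Lyapunov functions, following Lamperti \cite{La60} and \cite{GRS04}. The proof of Theorem \ref{thm:rates}(c) adapts the argument of \cite{BG80}.

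Section \ref{sec:construction} constructs the regeneration times. Section \ref{sec:mart} compares the joint process with an independent one and derives the hitting estimates. Theorems \ref{thm:main} and \ref{thm:rates} are proved in Section \ref{sec:trees} and Theorem \ref{thm:web} in Section \ref{sec:web}. Two computations are postponed to the Appendix.

\section{Construction of the process}\label{sec:construction}

We put $m:=d-1$. Unless stated otherwise, distances refer to $|\cdot|$, and `above' means strictly above. Positive constants $c,C$ depend only on the model and may change from line to line. An estimate containing $C_q$ holds for every $q\geq1$.

Both models can be built from a Poisson process $\cN$ on $\X\times[0,1]$ whose intensity is $\lambda$ times the product of Lebesgue or counting measure on $\X$ with Lebesgue measure on $[0,1]$. On the lattice we take $\lambda=-\log(1-p)$. The vertices are the locations of the points of $\cN$, and the label of a vertex is the smallest mark at that location. Only the order of the labels matters, so $G$ has the right law. We identify $A\subset\R^d$ with $(A\cap\X)\times[0,1]$. Let $\cF_t$ be generated by the points of $\cN$ of height at most $t$.

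Fix an integer $\kappa$ with $\kappa^{-1}|x|\le\|x\|\le\kappa|x|$, and set $b:=\kappa^2$ and $K:=2b+1$. If $U$ is the label of $h(x)$, the set explored in finding $h(x)$ is
\[
D(x):=\bigl\{(y,u): y(d)>x(d),\ (\|y-x\|,u)\le(\|h(x)-x\|,U)\text{ lexicographically}\bigr\}.
\]
It contains exactly one point of $\cN$. With $\rad(x):=\kappa\|h(x)-x\|$, the set $D(x)$ lies within distance $\rad(x)$ of $x$, and
\begin{equation}\label{eq:rad}
\rad(x)\le b\,|y-x|\quad\text{for every vertex $y$ above }x.
\end{equation}
We shall examine $\cN$ successively in sets which are either determined by what is already known, or of the form $D(x)$ with $x$ already known. Given what has been seen, $\cN$ is then again Poisson outside the examined sets. This is the strong Markov property for stopping sets (see Zuyev \cite{Zu99}).

For an integer $\ell\geq2$, call $B\subset\R^d$ \emph{$\ell$-regular} if
\begin{itemize}
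\item[(R1)] every $x\in B$ has a vertex above it within distance $\ell$;
\item[(R2)] there are no vertices $y_0,\dots,y_n$ of strictly increasing heights with $n=\ell^{d+1}$, $y_0\in B$, $|y_{j+1}-y_j|\le K\ell$ for all $j$, and $y_n(d)-y_0(d)\le K\ell$.
\end{itemize}

\begin{lemma}\label{lem:regular}
(a) A cube of side $a\geq1$ fails to be $\ell$-regular with probability at most $Ca^de^{-c\ell}$.

(b) Suppose that the cube of radius $K\ell^{d+2}$ about $x$ is $\ell$-regular. If $v$ is on the path from $x$ and $v(d)\le x(d)+K\ell$, then $\rad(v)\le b\ell$ and $D(v)$ lies within distance $K\ell^{d+2}$ of $x$.
\end{lemma}

The proof is in the Appendix. By (a) and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{eq:BC}
[-n,n]^d\text{ is $\lceil\log^2n\rceil$-regular for all large }n.
\end{equation}
In particular the heights along every path tend to infinity, so $g_t$ is well defined. Note that $g_{t'}\circ g_t=g_{t'}$ for $t\le t'$.

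We follow $k$ paths, where $k=1$ or $2$. A \emph{state} consists of a level $t\in\Z$, positions $x^1,\dots,x^k\in\X$ of height at least $t$, a bounded \emph{history region} $\Delta$ above level $t$, and a finite configuration $\Psi\subset\Delta$. Started from this state, $\cN$ equals $\Psi$ in $\Delta$ and is Poisson elsewhere above level $t$. The \emph{size} of the state is the least integer $s\geq1$ such that $x^i(d)\le t+s$ for all $i$ and
\[
\Delta\subset\bigcup_{i}\,(\bar x^i+[-s,s]^m)\times(t,t+s].
\]
The state is \emph{clean} if every point of $\Psi$ is located at one of the $x^i$. The \emph{width} of a sequence of operations begun in this state is the supremum, over $i$, of the distances from $(\bar x^i,t)$ to the points examined for the $i$th path. Widths are subadditive.

Our first operation is a \emph{stage}. From a state of size $s$ we move to the level $t':=t+Ks$ and to the positions $g_{t'}(x^i)$. The new history region is the part above level $t'$ of the sets $D(v)$ examined on the way. The old region has no point above $t'$, so the result is a state, and it is clean.

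\begin{lemma}\label{lem:stage}
For a stage begun in any state of size $s$, the width $w$ and the new size $s'$ satisfy
\[
\E\,w^q\le C_q\,s^{q(d+2)},\qquad \E\,(s')^q\le C_q\,(1+\log s)^{q(d+2)}.
\]
\end{lemma}

\begin{proof}
Both bounds follow from the estimate, for integers $\ell\geq2$,
\begin{equation}\label{eq:stage}
\P\bigl(w>3K(s+\ell)^{d+2}\text{ or }s'>6K(2\ell)^{d+2}\bigr)\le C(s+\ell)^{d(d+2)}e^{-c\ell}.
\end{equation}
Put $\ell_1=s+\ell$, $a=K\ell_1^{d+2}$ and $o^i=(\bar x^i,t)$. Let $\cN^0$ be a Poisson process on the whole space that agrees with $\cN$ above level $t$ and outside $\Delta$. Assume that the cubes of radius $2a$ about the $o^i$ are both $\ell$-regular and $\ell_1$-regular for $\cN^0$. By Lemma \ref{lem:regular}(a), this fails with probability at most the right side of \eqref{eq:stage}.

Let $x$ lie in one of these cubes, with $x(d)\geq t$. Apply (R1) at the point $(\bar x,\,x(d)\vee(t+s))$. Since $\cN=\cN^0$ above level $t+s$, we get $\rad(x)\le b\ell_1$. Call a point \emph{old} if it is within distance $s$ of some $o^i$. The starting points are old, and vertices above level $t$ that are not old belong to $\cN^0$. Up to level $t'$ a path gains height at most $Ks$. So by (R2) it cannot visit more than $\ell_1^{d+1}$ vertices in succession that are not old. By induction along the path, each of its points $v$ with $v(d)\le t'$ is within distance $s+b\ell_1^{d+2}$ of some $o^i$, and $D(v)$ is within distance $a$ of the same $o^i$. If the cubes of radius $a$ about $o^1$ and $o^2$ are disjoint, no path passes from one to the other. Otherwise $|o^1-o^2|\le2a$. In both cases $w\le3a$.

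If $\ell\geq s$, this gives $s'\le 6a\le 6K(2\ell)^{d+2}$. Let $\ell<s$, and let $v$ be a point of one of the paths such that $v(d)\le t'$ and $D(v)$ reaches above $t'$. Since $\rad(v)\le b\ell_1<2bs$ and $t'=t+s+2bs$, we have $v(d)>t+s$. From $v$ onwards the path is therefore a path of $\cN^0$. Hence $\rad(v)\le b\ell$ and $v(d)>t'-b\ell$. By Lemma \ref{lem:regular}(b), both $D(v)$ and the new position of this path lie within distance $K\ell^{d+2}$ of $v$. Thus $s'\le2K\ell^{d+2}$.
\end{proof}

\begin{lemma}\label{lem:merge}
Let $k=2$. A stage begun in a clean state of size at most $s$ with $|\bar x^1-\bar x^2|\le r$ ends with equal positions with probability at least some $\delta(s,r)>0$.
\end{lemma}

\begin{proof}
Let $s_0\le s$ be the size and let $Q=(\lfloor\bar x^1\rfloor+[0,1)^m)\times(t+s_0,t+s_0+1]$. This cell is disjoint from $\Delta$ and lies within distance $r+s+1$ of both positions. Consider the points of $\cN$ above level $t$, outside $\Delta$, and within distance $b(r+s+1)$ of $\{x^1,x^2\}$. With probability bounded below there is exactly one such point $y$, and it lies in $Q$. By \eqref{eq:rad}, each path then steps either to $y$ or to the other position, and the latter is possible only if that position is higher. So both paths pass through $y$, and $y(d)\le t'$.
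\end{proof}

By Lemma \ref{lem:stage} we can fix an integer $R\geq1$ such that $\E s'\le s/2$ whenever $s>R$. Put $M:=b(R+1)+1$. A state is \emph{eligible} if it is clean, has size at most $R$ and, when $k=2$, satisfies $|\bar x^1-\bar x^2|>4M$.

Our second operation, a \emph{trial}, is applied to eligible states. Draw independent uniform offsets $\eta^i\in\{0,1\}^m$, and set $t^*:=t+R$, $c^i:=\lfloor\bar x^i\rfloor+\eta^i$ and
\[
B^i:=(c^i+[-M,M]^m)\times(t,t^*+M],\qquad Q^i:=(c^i+[0,1)^m)\times(t^*,t^*+1].
\]
The boxes $B^i$ are disjoint and cover $\Delta$, while the cells $Q^i$ do not meet $\Delta$. We examine the boxes. The trial \emph{succeeds} if, for each $i$, the set $B^i\setminus\Delta$ contains exactly one point $y^i$ of $\cN$, and this point lies in $Q^i$. For every eligible state and every value of the offsets, this has probability at least a constant $\epsilon>0$. A trial has width at most $R+M$. After a failure we add the boxes and their contents to the history, obtaining a state of size at most $R+M$.

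After a success, $|y^i-x^i|\le R+1$. So $D(x^i)\subset B^i$ by \eqref{eq:rad}, and since the state was clean, $h(x^i)=y^i$. We move to the state with level $t^*$, positions $y^i$, history region the part of $\bigcup_iB^i$ above level $t^*$, and $\Psi=\{y^1,\dots,y^k\}$. Given success, the offsets and the past, the marked points $y^i$ are independent and uniform in the cells $Q^i$. Hence \emph{the law of the new state depends only on $t^*$ and the centres $c^i$}. We call this random state the \emph{regeneration state} with this level and these centres. It is clean, and its size is $M$ or $M+1$.

A \emph{cycle}, begun in any state, starts with a stage. After each stage we proceed as follows. If $k=2$ and the two positions agree, the cycle ends by \emph{coalescence}. If the state is eligible we make a trial, and a success ends the cycle by \emph{regeneration}. If the cycle has not ended, we perform another stage.

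\begin{prop}\label{prop:cycle}
A cycle begun in a state of size $s$ ends almost surely, and its width satisfies $\E W^q\le C_q\,s^{q(d+2)}$.
\end{prop}

\begin{proof}
Let $I_j$ indicate that a $j$th stage is performed and does not end in coalescence, and let $s_j$ be the size after it. Condition on the past up to the end of this stage, with $I_j=1$. If $s_j>R$, there is no trial and $s_{j+1}$ has conditional mean at most $s_j/2$. If $s_j\le R$, then either a trial is made, or Lemma \ref{lem:merge} applies with $r=4M$. So $I_{j+1}=0$ with conditional probability at least a constant $\epsilon'>0$. In this case the next stage, if any, starts from size at most $R+M$, so $s_{j+1}I_{j+1}$ has conditional mean at most a constant $C_0$.

Put $a=2C_0/\epsilon'$ and $U_j=(s_j+a)I_j$. In both cases the conditional mean of $U_{j+1}$ is at most $(1-c)U_j$. Hence $\E U_j\le Cse^{-cj}$, and the cycle ends. Since $(1+\log s)^{q(d+2)}\le C_qs$, Lemma \ref{lem:stage} now gives $\E[s_j^qI_j]\le C_qse^{-cj}$. Let $w_j$ be the width of the trial and the stage that follow the $j$th stage, operations not performed being ignored. Then
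\[
\E w_j^q\le C_q\,\E\bigl[s_j^{q(d+2)}I_j\bigr]\le C_q\,se^{-cj}.
\]
Adding the width of the first stage and using Minkowski's inequality completes the proof.
\end{proof}

Now run cycles one after another, numbered $l=0,1,\dots$. Let $W_l$ be the width of cycle $l$, let $T_l$ be its final level and, if it ends by regeneration, let $c^i_l$ be the centres. At the end of cycle $l$ we condition on everything seen so far except the places and marks of the points $y^i$ within their cells. Given this information, the process restarts from a regeneration state. In particular
\begin{equation}\label{eq:moments}
\text{all conditional moments of $W_{l+1}$ are bounded by constants.}
\end{equation}
We first consider a single path.

\begin{prop}\label{prop:clt}
There are $\beta\in\R^m$ and a positive definite matrix $\Gamma$ such that the process $\bigl(n^{-1}(\bar g_{n^2t}(0)-\beta n^2t)\bigr)_{t\geq0}$ converges in distribution, for the locally uniform topology, to Brownian motion with covariance $\Gamma$.
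\end{prop}

\begin{proof}
Take $k=1$. The triples $(c_{l+1}-c_l,\,T_{l+1}-T_l,\,W_{l+1})$, $l\geq0$, are i.i.d.\ with all moments finite. Let $\beta=\E(c_1-c_0)/\E(T_1-T_0)$, and let $\Gamma$ be the covariance of $c_1-c_0-\beta(T_1-T_0)$ divided by $\E(T_1-T_0)$. In a trial, every value of the offset leads to success with positive probability. As $\lfloor\bar x\rfloor$ and the level take countably many values, the support of $(c_1-c_0,T_1-T_0)$ contains a set $(a+\{0,1\}^m)\times\{t\}$. So $\Gamma$ is positive definite. Between levels $T_l$ and $T_{l+1}$ the path stays within horizontal distance $W_{l+1}+1$ of $c_l$, and $\max_{l\le Cn^2}W_l/n\to0$ in probability. The result follows from Donsker's theorem and the law of large numbers for $T_l$.
\end{proof}

For $k=2$, let $\nu\in\{0,1,\dots,\infty\}$ be the number of the cycle that ends by coalescence. Put $Z_l:=c^1_l-c^2_l$ for $l<\nu$ and $Z_l:=0$ for $l\geq\nu$, and put $W_l:=0$ for $l>\nu$. By translation invariance, $(Z_l)$ is a Markov chain on $\{z\in\Z^m:|z|>2M\}\cup\{0\}$, absorbed at $0$. We write $\P_z$ for the law of the process given $Z_0=z$. The construction gives
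\begin{equation}\label{eq:jumps}
|Z_0-(\bar x^1-\bar x^2)|\le2W_0,\qquad |Z_{l+1}-Z_l|\le4W_{l+1}.
\end{equation}
A cycle begins with a stage, so Lemma \ref{lem:merge} gives
\begin{equation}\label{eq:absorb}
\inf_{|z|\le r}\P_z(\nu\le1)>0\quad\text{for every }r.
\end{equation}
The two positions at level $T_l$ are distinct for $l<\nu$, and each cycle raises the level by at least one. Hence, starting from level $t$ with $x^1\neq x^2$,
\begin{equation}\label{eq:time}
t+\nu\le\cT(x^1,x^2)\le t+\sum_{l\le\nu}W_l .
\end{equation}
Finally, \eqref{eq:moments} and Burkholder's inequality give a constant $C_1$ such that
\begin{equation}\label{eq:burk}
\P_z(W_1+\dots+W_n>C_1n)\le C_qn^{-q}\quad\text{for all $z$ and $n\ge1$}.
\end{equation}

\section{Independent processes and martingales}\label{sec:mart}

\subsection{Coupling with independent processes}

\begin{prop}\label{prop:indep}
There is a symmetric random vector $\xi\in\Z^m$, with all moments finite, such that the law of $Z_1-z$ under $\P_z$ is within $C_q|z|^{-q}$ of the law of $\xi$ in total variation. The support of $\xi$ contains a translate of $\{0,1\}^m$. In particular its covariance matrix $\Sigma$ is positive definite.
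\end{prop}

\begin{proof}
We define an \emph{independent cycle}. Give each of the two paths its own Poisson process and its own history, and start each from a one-path regeneration state at a common level. Follow the rules of a cycle, with these changes. The size is the larger of the two individual sizes, the condition $|\bar x^1-\bar x^2|>4M$ is dropped, and there is no coalescence. As before, a trial succeeds only if it succeeds for both paths. Let $W^{\rm ind}$ be the width, and let $\xi$ be the displacement of the first centre minus that of the second. The law of $(W^{\rm ind},\xi)$ does not depend on the starting centres. Exchanging the paths shows that $\xi$ is symmetric.

Let the starting centres differ by $z$, with $r:=|z|/10>M$. Construct the joint process by using the $i$th Poisson process in the cube of radius $r+1$ about the $i$th centre, and an independent process elsewhere. While the width is less than $r$, the two paths examine disjoint regions. Each is within distance $2r$ of its own history and at horizontal distance more than $2r$ from the other history, so the two notions of size agree. Also $|\bar x^1-\bar x^2|\geq8r-2>4M$. Thus the joint and independent cycles perform the same operations until the width reaches $r$. It follows that $\{W^{\rm ind}<r\}=\{W_1<r\}$, and that $Z_1-z=\xi$ on this event. By \eqref{eq:moments} its complement has probability at most $C_qr^{-q}$. This proves that the independent cycle ends, that $\xi$ has all moments, and the total variation bound. The assertion about the support follows by varying the offset $\eta^1$ in the last trial, as in Proposition \ref{prop:clt}.
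\end{proof}

\subsection{Martingales and hitting estimates}

Let $\rho(z):=\max\{1,(z^{\top}\Sigma^{-1}z)^{1/2}\}$, so that $\rho(z)\asymp1+|z|$. For a function $f$ on $[1,\infty)$, write $\cL f(z):=\E_zf(\rho(Z_1))-f(\rho(z))$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:drift}
Fix $a\in\R$. As $\rho=\rho(z)\to\infty$,
\[
\cL(r^a)=\tfrac12a(a+m-2)\rho^{a-2}+O(\rho^{a-3}),\qquad
\cL(\log r)=\tfrac12(m-2)\rho^{-2}+O(\rho^{-3}).
\]
\end{lemma}

We use the following functions:
\[
\begin{array}{c|ccc}
 & m=1 & m=2 & m\geq3\\ \hline
f_\pm(r) & r\mp\frac12r^{1/2} & \log r\pm\frac12r^{-1/2} & r^{2-m}\pm\frac12r^{3/2-m}\\[2pt]
\varphi(r) & 1 & 1/\log r & r^{2-m}\\[2pt]
u(r) & r & \log r &
\end{array}
\]
By Lemma \ref{lem:drift} we can fix $r_0\geq2$ such that, whenever $\rho(z)>r_0$,
\begin{equation}\label{eq:signs}
\cL f_+\geq0\geq\cL f_-,\qquad \cL(r^2)\geq\tfrac12,\qquad
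\operatorname{sgn}(\tfrac72-m)\,\cL(r^{7/2-m})\geq\tfrac14\rho^{3/2-m}.
\end{equation}
For $L>r_0$ define
\[
\tau_0:=\inf\{l:\rho(Z_l)\le r_0\},\qquad \tau_L:=\inf\{l:\rho(Z_l)\geq L\},\qquad\tau:=\tau_0\wedge\tau_L.
\]
Note that $\tau_0\le\nu$.

\begin{prop}\label{prop:hit}
\begin{itemize}
\item[(a)] Let $m\le2$. For $L\geq2$ we have $\P_z(\nu>L^2)\le Cu(2+|z|)/u(L)$. If $|z|$ is sufficiently large and $L\geq|z|$, then $\P_z(\nu>L^2)\geq c\,u(|z|)/u(L)$.
\item[(b)] If $m\geq3$, then $\P_z(\nu<\infty)\le C\rho(z)^{2-m}$. If $m\geq2$, then
\[
\P_z(\tau_0<\tau_L)\le C\varphi(L)\,(L/\rho(z))^{m-3/2}.
\]
\item[(c)] For all $m$, $L\geq2$ and $|z|\le L$, we have $\P_z(\nu\le CL^2)\geq c\,\varphi(L)$.
\end{itemize}
\end{prop}

\begin{proof}
In the upper bounds we may assume that $L$ is large and $\rho(z)<L$. We apply Dynkin's formula
\[
\E_zf(\rho(Z_\zeta))=f(\rho(z))+\E_z\sum_{l<\zeta}\cL f(Z_l)
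\]
at various stopping times $\zeta$. By \eqref{eq:absorb}, the expected number of $l<\nu$ with $\rho(Z_l)\le r_0$ is bounded. So these $l$ contribute $O(1)$ to the sum.

Let $\zeta=\nu\wedge\tau_L$, and let $\zeta'\le\zeta$ be a stopping time. If $\rho(Z_{\zeta'})\geq2L$, the last jump increased $\rho$ by at least $\rho(Z_{\zeta'})/2\geq L$. So \eqref{eq:moments} and \eqref{eq:jumps} give
\begin{equation}\label{eq:over}
\E_z\bigl[\rho(Z_{\zeta'})^2;\ \rho(Z_{\zeta'})\geq2L\bigr]\le CL^{-3}\,\E_z\zeta'.
\end{equation}
Dynkin's formula for $r^2$ gives $\frac12\E_z(\zeta\wedge n)\le4L^2+C+CL^{-3}\E_z(\zeta\wedge n)$. Hence $\E_z\zeta\le CL^2$. This justifies the formula at $\zeta$ and at $\tau$, and shows that the right side of \eqref{eq:over} is $O(1/L)$. Using $r^2$ once more,
\begin{equation}\label{eq:exit}
\E_z\zeta\le8L^2\,\P_z(\tau_L<\nu)+C.
\end{equation}

(a) Since $f_-+1\geq u\geq0$, Dynkin's formula gives $u(L)\P_z(\tau_L<\nu)\le f_-(\rho(z))+C$. The upper bound follows from this, \eqref{eq:exit}, and
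\[
\P_z(\nu>L^2)\le\P_z(\tau_L<\nu)+L^{-2}\E_z\zeta.
\]
For the lower bound, let $r_0<\rho(z)<L$. By \eqref{eq:signs} and \eqref{eq:over},
\[
f_+(\rho(z))\le\E_zf_+(\rho(Z_\tau))\le C+(u(2L)+1)\,\P_z(\tau_L<\tau_0).
\]
So $\P_z(\tau_L<\tau_0)\geq c\,u(\rho(z))/u(L)$ once $\rho(z)$ is large. Next start from a point with $\rho\geq L$, and stop when $\rho\le L/4$ or after $\lfloor\epsilon_0L^2\rfloor$ steps. As $\cL(r^{-1})\le C\rho^{-3}$, the probability of reaching $\{\rho\le L/4\}$ in this time is at most $(1+C\epsilon_0)/4$. This is at most $\frac12$ for a small constant $\epsilon_0$. Therefore $\P_z(\nu>\epsilon_0L^2)\geq c\,u(\rho(z))/u(L)$. Replacing $L$ by a constant multiple gives the claim.

(b) For $m\geq3$, the function $f_-$ lies between $\frac12r^{2-m}$ and $r^{2-m}$, and $f_-(\rho(Z_{l\wedge\tau_0}))$ is a supermartingale. So $\P_z(\tau_0<\infty)\le C\rho(z)^{2-m}$, which gives both claims. For $m=2$ use $f=\log(2L)+1-f_+$. We have $\cL f\le0$ on $\{\rho>r_0\}$, $f\geq0$ on $[1,2L]$, and $f\geq\log L-C$ on $[1,r_0]$. With \eqref{eq:over}, this yields
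\[
(\log L-C)\,\P_z(\tau_0<\tau_L)\le\log(L/\rho(z))+C\le C(L/\rho(z))^{1/2}.
\]

(c) For $m=1$ this follows from (a), and for bounded $z$ from \eqref{eq:absorb}. Let $m\geq2$ and let $z$ be large. As $\varphi$ is decreasing and changes by a bounded factor on doubling, it suffices to treat $L=2\rho(z)$. Put $P=\P_z(\tau_0<\tau_L)$. Stopping $f_+$ (for $m\geq3$) or $f_-$ (for $m=2$) at $\tau$ gives, respectively,
\[
(L/2)^{2-m}\le\tfrac32P+\tfrac32L^{2-m},\qquad
\log(L/2)\geq(1-P)\bigl(\log L-\tfrac12L^{-1/2}\bigr)-\tfrac12P.
\]
In both cases $P\geq c\,\varphi(L)$. By the Markov property and (b),
\[
\E_z[\tau;\tau_0<\tau_L]=\E_z\sum_{l<\tau}\P_{Z_l}(\tau_0<\tau_L)
\le C\varphi(L)L^{m-3/2}\,\E_z\sum_{l<\tau}\rho(Z_l)^{3/2-m}.
\]
By the last inequality in \eqref{eq:signs}, the final expectation is at most $4\E_z\rho(Z_\tau)^{7/2-m}$ if $m\le3$, and at most $4\rho(z)^{7/2-m}$ if $m\geq4$. Either bound is $O(L^{7/2-m})$. Hence $\E_z[\tau;\tau_0<\tau_L]\le C\varphi(L)L^2$. Markov's inequality now gives $\P_z(\tau_0\le AL^2)\geq c\,\varphi(L)$ for a large constant $A$. Finally apply \eqref{eq:absorb} at time $\tau_0$.
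\end{proof}

\section{Trees and forest}\label{sec:trees}

In this section we prove Theorems \ref{thm:main} and \ref{thm:rates}. Two points $x,y\in\X$ of height $0$, with empty history, form a state of size $1$. For such a state the moments of $W_0$ are bounded uniformly in $x$ and $y$.

\subsection{$d=2$ and $d=3$}

By Proposition \ref{prop:hit}(a), the paths started from any state merge almost surely. Under the two-point Palm distribution of $\cN$, the paths from the two added points start from a state, with $\Delta=\Psi$ consisting of these points. By the Mecke formula, almost surely the paths from any two vertices merge. So $G$ is connected. It has no cycle, since the lowest vertex of a cycle would have two edges going upwards.

For Theorem \ref{thm:rates}(a), put $n=\lfloor t/(2C_1)\rfloor$. By \eqref{eq:time},
\[
\P(\cT>t)\le\P(\nu>n)+\P(W_0>t/2)+\P(W_1+\dots+W_n>C_1n).
\]
The first term is at most $C\,\E u(2+r+2W_0)/u(\sqrt n)\le Cu(r)/u(\sqrt t)$, and the other two are $O(1/t)$. Conversely, for large $r$ we have $W_0\le r/4$, and so $r/2\le|Z_0|\le3r/2$, with probability at least $\frac12$. Proposition \ref{prop:hit}(a) with $L=2\sqrt t$ then gives $\P(\cT>t)\geq\P(\nu>L^2)\geq c\,u(r)/u(\sqrt t)$. \qed

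\subsection{$d\geq4$}

Put $H(z)=\P_z(\nu<\infty)$ for $|z|>2M$, and $H(z)=1$ for the other $z\in\Z^m$. Then $H\asymp\rho^{2-m}$ by Proposition \ref{prop:hit}(b) and (c). Since $H(z)=\E_zH(Z_1)$ for $|z|>2M$, Proposition \ref{prop:indep} shows that
\[
F(z):=H(z)-\E H(z+\xi)\quad\text{satisfies}\quad|F(z)|\le C_q(1+|z|)^{-q}.
\]
The random walk with step $\xi$ is irreducible, aperiodic and centred, and has all moments. For such a walk on $\Z^m$, $m\geq3$, the Green function satisfies $\mathrm{Gr}(z)\sim c_0\rho(z)^{2-m}$ with $c_0>0$ (see Lawler and Limic \cite[Section 4.3]{LL10}). The walk is transient and $H$ vanishes at infinity, so iterating the definition of $F$ gives $H(z)=\sum_y\mathrm{Gr}(y-z)F(y)$. Hence $\rho(z)^{m-2}H(z)\to c_0\sum_yF(y)$. This limit is positive because $H\asymp\rho^{2-m}$.

Now $\P(\cT(x,y)<\infty)=\E H(Z_0)$. By \eqref{eq:jumps}, $|Z_0-(\bar x-\bar y)|\le\sqrt r$ outside an event of probability $O(r^{-d})$. This proves Theorem \ref{thm:rates}(b).

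Take $j$ points of height $0$ at mutual distances at least $r$. The probability that two of their paths merge is at most $Cj^2r^{3-d}$. Letting $r\to\infty$ shows that $G$ has at least $j$ components almost surely. As $j$ is arbitrary, Theorem \ref{thm:main}(a) is proved. \qed

\subsection{The density of surviving paths}

Consider a random set whose law is invariant under a lattice of horizontal translations. Its \emph{density} is its mean number of points per unit of horizontal volume. By the mass transport principle, its image under a covariant map has the same density if points are counted with multiplicity, and so has no larger density otherwise. In particular $\theta$ is non-increasing.

Lemma \ref{lem:regular}(a) gives $\P(\rad(v)>r)\le Ce^{-cr}$. So by the Mecke formula, for $\ell\geq0$, the vertices $v$ with $v(d)\le t$ and $v(d)+\rad(v)>t+\ell$ have density at most $Ce^{-c\ell}$. Taking $t=\ell=0$ shows that $\theta(0)<\infty$. Let $S_t^\ell$ be the set of points $g_t(x)$, where $x\in V$, $x(d)\le0$, and no such $v$ lies on the path from $x$. Then $S^\ell_t\subset S_t$, its points have heights in $(t,t+\ell]$, and
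\begin{equation}\label{eq:adapted}
S_t^\ell\text{ is $\cF_{t+\ell}$-measurable},\qquad S_t\setminus S_t^\ell\text{ has density at most }Ce^{-c\ell}.
\end{equation}

\begin{prop}\label{prop:decay}
There is an integer $A$ such that, for all large integers $L$ and all integers $t\geq0$,
\[
\theta(t+AL^2)\le\theta(t)-c\,\varphi(L)\bigl(\theta(t)-3L^{-m}\bigr).
\]
\end{prop}

\begin{proof}
Let $\ell=\lceil L^{\gamma}\rceil$ with $\gamma=\frac12(d+2)^{-2}$, and let $t'=t+AL^2$. Tile $\R^m$ by translates of $\Lambda=[0,L)^m$. Over each tile, choose the lexicographically first point of $S_t^\ell$, if there is one, as the \emph{root}. Call another point of $S^\ell_t$ over that tile \emph{removed} if it has the same image under $g_{t'}$ as the root. The points of $S_t$ that are not removed are mapped onto $S_{t'}$ by $g_{t'}$. So
\[
\theta(t')\le\theta(t)-L^{-m}\,\E\,\#\{\text{removed points over }\Lambda\}.
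\]

Condition on $\cF_{t+\ell}$, and fix a point $y\in S_t^\ell$ over $\Lambda$ other than the root. Follow the paths from $y$ and from the root until they are above level $t+\ell$. This produces a state at level $t+\ell$. Call it \emph{good} if its size is at most $2K\ell^{d+2}$ and $|\bar x^1-\bar x^2|\le3L$. From a good state, $\E W_0\le C\sqrt L$ by Proposition \ref{prop:cycle}. So with probability at least $\frac12$ we have $W_0\le L$, and then $|Z_0|\le5L$. By Proposition \ref{prop:hit}(c), \eqref{eq:time} and \eqref{eq:burk}, there is a constant $A$ such that, from any good state, $y$ is removed with probability at least $c\,\varphi(L)$.

Let $E$ be the event that the cube of radius $2L$ about $(0,t)$ is $\ell$-regular. On $E$ the state is good, by Lemma \ref{lem:regular}(b). Hence
\[
\P(y\text{ is removed}\mid\cF_{t+\ell})\geq c\,\varphi(L)\,\P(E\mid\cF_{t+\ell}).
\]
Let $n_\Lambda$ be the number of points of $S^\ell_t$ over $\Lambda$. Summing over $y$,
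\[
\E\,\#\{\text{removed points over }\Lambda\}\geq c\,\varphi(L)\bigl(\E n_\Lambda-1-\E[n_\Lambda\one_{E^c}]\bigr).
\]
For large $L$ we have $\E n_\Lambda\geq L^m\theta(t)-1$ by \eqref{eq:adapted}. Also $n_\Lambda\le\#(\cN\cap(\Lambda\times(t,t+\ell]))$, so $\E[n_\Lambda\one_{E^c}]\le1$ by the Cauchy--Schwarz inequality and Lemma \ref{lem:regular}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rates}(c)]
While $\theta\geq6L^{-m}$, each period of length $AL^2$ multiplies $\theta$ by at most $1-c\,\varphi(L)$. So $\theta$ falls from $6(L/2)^{-m}$ to $6L^{-m}$ within time $CL^2/\varphi(L)$. Summing over dyadic $L$ and using $\theta(0)<\infty$, we obtain
\[
\theta\bigl(CL^2/\varphi(L)\bigr)\le6L^{-m}\quad\text{for large dyadic }L.
\]
Here $L^2/\varphi(L)$ equals $L^2$, $L^2\log L$ or $L^m$, according as $m=1$, $m=2$ or $m\geq3$. This gives the three upper bounds.

For the lower bounds we may take $t$ large. Call a point $x$ of $\cN$ \emph{tame} if $-1<x(d)\le0$ and
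\[
|\bar g_{x(d)+s}(x)-\bar x-\beta s|\le A'\sqrt t\quad\text{for }0\le s\le t+1.
\]
By Proposition \ref{prop:clt} and the Mecke formula, we can fix $A'$ so that the tame points have density at least $\lambda/2$.

Suppose that $x$ and $y$ are tame and $g_t(x)=g_t(y)$. Then $|\bar x-\bar y|\le C\sqrt t$, and the two paths are within horizontal distance $C\sqrt t$ at all levels in $[0,t]$. Under the two-point Palm distribution, start the chain $Z$ from the state of size $1$ at level $-1$ formed by $x$ and $y$. For $l<\nu$ we have $0\le T_l\le t$, and so $|Z_l|\le C\sqrt t$. Thus $\tau_0<\tau_L$, where $L$ is a suitable constant multiple of $\sqrt t$. For $m\geq2$, Proposition \ref{prop:hit}(b) and \eqref{eq:jumps} bound the probability of this event by
\[
C\varphi(L)\bigl(L/(1+|\bar x-\bar y|)\bigr)^{m-3/2}.
\]
For $m=1$ we bound it by $1=\varphi(L)$. Integrating over $|\bar x-\bar y|\le C\sqrt t$, such pairs have density at most $CL^m\varphi(L)$.

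For $w\in S_t$, let $n(w)$ be the number of tame points $x$ with $g_t(x)=w$. By mass transport, the weights $n(w)$ have density at least $\lambda/2$, and the weights $n(w)^2$ have density at most $\lambda+CL^m\varphi(L)$. The Cauchy--Schwarz inequality gives $\theta(t)\geq c/(L^m\varphi(L))$, which is the required bound in each case.
\end{proof}

\subsection{Ends}

We prove Theorem \ref{thm:main}(b). Almost surely, for every vertex $w$ and every $j\in\Z$, only finitely many descendants of $w$ lie above level $j$. Indeed, if $v$ is such a descendant and $|v|$ is large, then \eqref{eq:BC} and Lemma \ref{lem:regular}(b) give $|w-v|\le C(\log|v|)^{2(d+2)}$, which is impossible.

Suppose that $w$ has infinitely many descendants, and fix an integer $j<w(d)$. For each integer $t\geq0$ there is then a descendant $x$ with $x(d)\le j-t$. The point $g_j(x)$ is $w$ or one of its finitely many descendants above level $j$. So the decreasing sets $\{g_j(x):x\in V,\ x(d)\le j-t\}$ have a common point. But their intersection has density at most $\inf_t\theta(t)=0$, and is almost surely empty. This is a contradiction.

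Finally, a simple path in $G$ that once steps downwards must continue downwards, because each vertex has only one edge going upwards. So every infinite simple path follows $h$. Any two such paths in one component merge, so each component has one end. \qed

\section{Brownian web}\label{sec:web}

Let $d=2$, and take $\beta$ and $\sigma^2=\Gamma$ from Proposition \ref{prop:clt}. By \eqref{eq:BC} a bounded set meets only finitely many edges. So the paths are locally equicontinuous and $\mathcal X_n\in\mathcal H$.

\begin{lemma}\label{lem:noncross}
Let $x,y\in\R^2$. If the segments $[x,h(x)]$ and $[y,h(y)]$ share a point $o$ lying below both $h(x)$ and $h(y)$, then $h(x)=h(y)$. Hence two paths coincide from the moment they meet, and paths do not cross.
\end{lemma}

\begin{proof}
The vertex $h(y)$ is above $x$, and $h(x)$ is above $y$. So $\|h(y)-x\|\geq\|h(x)-x\|$ and $\|h(x)-y\|\geq\|h(y)-y\|$. The triangle inequality through $o$ gives
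\[
\|h(y)-x\|+\|h(x)-y\|\le\|h(x)-x\|+\|h(y)-y\|.
\]
Both comparisons are therefore ties. Each of $h(x)$ and $h(y)$ then has a label at most that of the other, so they are equal.
\end{proof}

For $\bp=(a,s)\in\Q^2$, let $Y_n^\bp$ be the scaled path from $(\lfloor\sigma na+\beta n^2s\rfloor,\lfloor n^2s\rfloor)$. After its first step it is a path of $\mathcal X_n$, and this step is negligible in the limit. By Proposition \ref{prop:clt}, $Y^\bp_n$ converges in distribution to a standard Brownian motion started at $\bp$. Put $\ell=\lceil\sqrt n\rceil$, and let $E_n$ be the event that $[-n^3,n^3]^2$ is $\ell$-regular. Then $\P(E_n)\to1$.

\subsection{Convergence of finitely many paths}

\begin{prop}\label{prop:fdd}
For distinct $\bp_1,\dots,\bp_k\in\Q^2$, the paths $(Y_n^{\bp_1},\dots,Y_n^{\bp_k})$ converge in distribution to coalescing standard Brownian motions started at these points.
\end{prop}

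\begin{proof}
Let $(Y^1,\dots,Y^k)$ be a subsequential limit, and fix a time horizon $\bar t$. We begin with the resampling used in \cite{RSS16} (compare \cite{FFW05}). Let $\Delta$ be the union of the sets $D(v)$ examined by the first $k-1$ paths up to level $n^2\bar t$. Replace $\cN$ inside $\Delta$ by an independent copy. The result is a Poisson process independent of these $k-1$ paths up to that level. The $k$th path is the same in the two configurations up to its first point $v$ for which $D(v)$ meets $\Delta$. With probability tending to one, $E_n$ holds and the paths stay in $[-n^3,n^3]^2$. Then such a point $v$ is within distance $2b\ell=o(n)$ of one of the other paths. Passing to the limit, we obtain the following statement on the time interval up to $\bar t$.
\begin{itemize}
\item[$(*)$] Until it first meets one of $Y^1,\dots,Y^{k-1}$, the path $Y^k$ agrees with a Brownian motion independent of them.
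\end{itemize}
By induction on $k$, it remains to show that any two of the limit paths stay together after meeting.

Let these be $Y$ and $Y'$, where $Y'$ starts at time $s$ and $Y$ starts no later. Then $Y'$ is independent of $Y(s)$. Indeed, the discrete version of $Y'$ depends only on $\cN$ above level $\lfloor n^2s\rfloor$, while on $E_n$ the points up to that level determine the other path until it is within distance $b\ell$ of the level. Let $\chi$ be the sign of $Y'(s)-Y(s)$, which is almost surely non-zero. The paths do not cross and each is a Brownian motion. So, for $t>s$,
\[
\E|Y'(t)-Y(t)|=\E\bigl[\chi\,(Y'(t)-Y(t))\bigr]=\E|Y'(s)-Y(s)|.
\]
On the other hand, $(*)$ for this pair and optional stopping give
\[
\E\bigl[\,|Y'(t)-Y(t)|;\ \text{no meeting by time }t\,\bigr]=\E|Y'(s)-Y(s)|.
\]
Hence $Y'(t)=Y(t)$ almost surely on the event that they have met by time $t$.
\end{proof}

\subsection{Identification of the limit}

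Proposition \ref{prop:fdd} is condition $(I_1)$ of \cite{FINR04}. A sequence of random elements of $\mathcal H$ with non-crossing paths that satisfies this condition is tight \cite[Proposition B.2]{FINR04}. Pass to a subsequence along which $\mathcal X_n$ and all the $Y_n^\bp$ converge jointly, to $\mathcal Z$ and $(Y^\bp)$. The closure $\mathcal W$ of $\{Y^\bp:\bp\in\Q^2\}$ is a Brownian web, $\mathcal W\subset\mathcal Z$, and the paths of $\mathcal Z$ do not cross. We show that $\mathcal Z\subset\mathcal W$, using the density bound in the manner of Newman {\it et al.}\ \cite{NRS05}.

For rationals $s<t$, form the set $S^\ell_{n^2t}$ of \eqref{eq:adapted} with the starting level $0$ replaced by $\lfloor n^2s\rfloor$. Let $A_n^{s,t}$ be the counting measure of the values $(\bar y-\beta n^2t)/(\sigma n)$, for $y$ in this set. By Theorem \ref{thm:rates}(c), its mean on each bounded interval is bounded in $n$. Along a further subsequence these measures converge vaguely, jointly with the paths, to locally finite counting measures $A^{s,t}$. Since $A^{s,t}_n$ is $\cF_{n^2t+\ell}$-measurable, $A^{s,t}$ is independent of the paths $Y^\bp$ that start after time $t$.

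With probability tending to one, $E_n$ holds and the exceptional set in \eqref{eq:adapted} has no point with $|\bar y|\le n^3$. By Lemma \ref{lem:noncross}, the next vertex of a path passing through a point $o$ is $h(o)$. On $E_n$ it is within distance $b\ell$ of $o$, for $o\in[-n^3,n^3]^2$. Using Skorohod's representation, we conclude that almost surely
\begin{equation}\label{eq:atoms}
\pi\in\mathcal Z,\quad s_\pi<s,\quad|\pi(t)|<\infty\quad\Longrightarrow\quad\pi(t)\text{ is an atom of }A^{s,t}.
\end{equation}

Fix a rational $\epsilon>0$ and rationals $t_j$ decreasing strictly to $t$. Say that $a\in\R$ is \emph{enclosed} if there are rationals $a^-<a<a^+$ such that, for infinitely many $j$, the paths $Y^{(a^-,t_j)}$ and $Y^{(a^+,t_j)}$ meet by time $t+\epsilon$. For given $a^\pm$, Fatou's lemma shows that this has probability at least $1-C(a^+-a^-)/\sqrt\epsilon$. So each fixed $a$ is almost surely enclosed. By independence, all atoms of $A^{s,t}$ are almost surely enclosed, for all rational $s,t,\epsilon$. If $\pi$ is as in \eqref{eq:atoms}, then $a^-<\pi(t_j)<a^+$ for large $j$, and $\pi$ cannot cross the two enclosing paths. Hence $\pi$ agrees from time $t+\epsilon$ onwards with some $Y^\bp$ that starts at a time in $(t,t+\epsilon]$.

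Now let $\pi\in\mathcal Z$ be finite at rational times decreasing to $s_\pi$. Letting $t\downarrow s_\pi$ and $\epsilon\downarrow0$, we obtain a sequence of paths $Y^\bp$ whose starting times tend to $s_\pi$. Every limit point of this sequence in the compact set $\mathcal W$ agrees with $\pi$ after time $s_\pi$, and so equals $\pi$. Thus $\pi\in\mathcal W$.

If $\pi(t)=\pm\infty$ at a rational time $t>s_\pi$, then $\pi$ keeps this value afterwards, because it cannot cross the paths $Y^{(a,t)}$, $a\in\Q$. So the only remaining elements of $\mathcal Z$ are the paths identically equal to $+\infty$ or $-\infty$, and the trivial path with $s_\pi=\infty$. All of these are limits of paths $Y^\bp$. Hence $\mathcal Z=\mathcal W$, which proves Theorem \ref{thm:web}. \qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:regular}]
(a) The cube meets at most $Ca^d$ cells $z+[0,1)^d$, $z\in\Z^d$. A vertex in $(\bar z+[0,1)^m)\times(z(d)+1,z(d)+\ell]$ serves in (R1) for every $x$ in the cell. This set is empty with probability $e^{-\lambda(\ell-1)}$.

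For (R2), the strictly increasing $n$-tuples of heights in an interval $(t,t+K\ell]$ have measure at most $(K\ell)^n/n!$, both for Lebesgue measure and for counting measure on $\Z$. By the Mecke formula, the expected number of forbidden sequences is at most
\[
Ca^d\,\bigl(\lambda(2K\ell+1)^m\bigr)^n\,\frac{(K\ell)^n}{n!}\le Ca^d\Bigl(\frac{C\ell^d}{n}\Bigr)^n=Ca^d\Bigl(\frac C\ell\Bigr)^{\ell^{d+1}}\le C'a^de^{-\ell}.
\]

(b) Let $v_j=h^j(x)$ and $n=\ell^{d+1}$. By (R1), \eqref{eq:rad} and induction, $|v_j-x|\le jb\ell$ and $\rad(v_j)\le b\ell$ for $j\le n$. Applying (R2) to $v_1,\dots,v_{n+1}$ gives $v_{n+1}(d)>x(d)+K\ell$. So only $j\le n$ need be considered. For these $j$, the set $D(v_j)$ is within distance $(n+1)b\ell\le K\ell^{d+2}$ of $x$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:drift}]
Let $w=\Sigma^{-1/2}z$ and $Y=\Sigma^{-1/2}(Z_1-z)$, and write $|\cdot|_2$ for the Euclidean norm. All moments of $Y$ are bounded uniformly in $z$, by \eqref{eq:moments} and \eqref{eq:jumps}. Proposition \ref{prop:indep} and the Cauchy--Schwarz inequality give
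\[
\E_zY=O(\rho^{-q}),\qquad\E_z[YY^{\top}]=I+O(\rho^{-q})\qquad\text{for every }q.
\]
The event $\{|Y|_2>\rho/2\}$ contributes $O(\rho^{-q})$ to each expectation involved, since the functions grow at most polynomially. On its complement we expand $|w+Y|_2^a$ to second order. The remainder is $O(\rho^{a-3}|Y|_2^3)$. So $\cL(r^a)$ equals half the Laplacian of $|\cdot|_2^a$ at $w$, up to $O(\rho^{a-3})$, and this Laplacian is $a(a+m-2)\rho^{a-2}$. The same argument applies to $\log|\cdot|_2$, whose Laplacian at $w$ is $(m-2)\rho^{-2}$.
\end{proof}

\end{document}
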